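\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\pf}{\noindent{\bf Proof. }}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ee}{\mathfrak e}
\begin{document}
\title{On uniqueness for complex-valued conductivities with more than half a derivative}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a bounded complex conductivity with uniformly positive real part in a planar Lipschitz domain is determined by its Dirichlet-to-Neumann map in the class $H^s$, for every $s>1/2$. In particular, uniqueness holds for bounded conductivities in $W^{1,p}$ for every $p>1$. The conductivities may be discontinuous on a dense set, and no smallness or genericity is assumed.
\end{abstract}

\section{Introduction}

Let $\mathcal O\subset\mathbb R^2=\mathbb C$ be a bounded Lipschitz domain. The potential of an alternating current in $\mathcal O$ satisfies
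\begin{equation}\label{eq}
Lu:=\dv(\gamma\nabla u)=0,\qquad \gamma\in L^\infty(\mathcal O;\mathbb C),\quad \Re\gamma\ge c>0 .
\end{equation}
The inverse conductivity problem asks whether $\gamma$ is determined by the Dirichlet-to-Neumann (D-t-N) map $\Lambda_\gamma$, which sends $u|_{\partial\mathcal O}$ to the normal component of $\gamma\nabla u$.

For real $\gamma$, uniqueness was proved by Nachman \cite{nachman} in $W^{2,p}$, $p>1$, by Brown and Uhlmann \cite{bu} in $W^{1,p}$, $p>2$, and by Astala and P\"aiv\"arinta \cite{ap} in $L^\infty$. These proofs depend on the absence of exceptional points in an associated scattering problem. Francini \cite{fr} allowed a small imaginary part. Bukhgeim's method \cite{bukh} avoids exceptional points, and it now reaches Schr\"odinger potentials in $L^p$, $p>1$, which correspond to $\gamma\in W^{2,p}$, see \cite{cw}, \cite{fe}. Lakshtanov and Vainberg \cite{lv} reconstructed generic complex conductivities in a subclass of $W^{1,p}$, $p>4$. Together with Tejero \cite{ltv} they proved uniqueness for all complex Lipschitz conductivities. Certain regular jumps were studied by Pombo \cite{pombo}.

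In the reduction to a Dirac system used in \cite{bu}, \cite{fr}, \cite{lv}, \cite{ltv}, the potential is $\nabla\log\gamma$, and scaling makes $W^{1,2}$ the limit for treating it as a perturbation. In dimensions $n\ge3$, the space $W^{1,2}$ is the actual threshold: Chen, Jiang, Liu and Tao \cite{cjlt} gave real uniformly elliptic counterexamples in $W^{1,p}$ for each $p<2$. We show that in the plane uniqueness persists for all $p>1$, even for complex $\gamma$. More than half a derivative in $L^2$ is enough.

Equal D-t-N maps define a map $T$ between the solutions of the two equations (compare \cite{lls}). The proof has two parts.

1. The map $T$ is local, possibly of infinite order (sections 3, 4). The reason is that weighted estimates at frequency $k$ lose only about $\exp(k^{2-2s})$, while localization gains $\exp(ck)$.

2. The map $T$ has order zero (sections 5--8). Otherwise it amplifies solutions along a circle of frequencies $\xi$. An amplified solution is locally either holomorphic or antiholomorphic, and Green's formula forces opposite types at $\xi$ and $-\xi$. A convexity argument shows that the type cannot change along the circle.

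Section 9 treats the boundary values of $\gamma$.

Several devices are borrowed. Lemma \ref{barrier} is modelled on Makarov's lower bound for the dimension of harmonic measure \cite{mak}. The decomposition into plane waves is in the spirit of P\'olya and Ehrenpreis, and the choice of scale in section 5 is a variant of Hofer's lemma. The use of contact points follows Wolff \cite{wolff}, and their measure is estimated as by Savin \cite{savin}. Lemma \ref{df} adapts an argument of Donnelly and Fefferman \cite{df}. Lemma \ref{const} uses the variance formula for determinantal processes (see \cite{berman}) and the commutator trace behind the Helton--Howe formula and the Hall conductance.

\section{Main results}

\begin{theorem}\label{main}
Let $\gamma_1,\gamma_2$ satisfy the conditions in (\ref{eq}) and belong to $H^s(\mathcal O)$ for some $s>1/2$. If $\Lambda_{\gamma_1}=\Lambda_{\gamma_2}$, then $\gamma_1=\gamma_2$ almost everywhere.
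\end{theorem}

\noindent{\bf Remarks.} 1) For $1<p<2$, the Gagliardo--Nirenberg inequality gives $W^{1,p}\cap L^\infty\subset H^{p/2}$. Thus the theorem covers bounded conductivities in $W^{1,p}$ for every $p>1$.

2) We make no claim for $s\le1/2$, so jumps across curves are not covered. The proof does not provide a reconstruction algorithm.

\medskip
We assume that $s<1$ and put $\rho=2-2s<1$. By Lemma \ref{bd}, the conductivities have extensions to $\mathbb C$ that satisfy (\ref{eq}), agree outside $\mathcal O$, and have $\gamma_j-1\in H^s(\mathbb C)$. Let $L_j$ be the corresponding operators, and fix a disc $D_0\supset\overline{\mathcal O}$. If $u\in H^1(D_0)$ and $L_1u=0$, let $Tu$ equal $u$ outside $\mathcal O$, and let it be the $L_2$-solution with the same trace inside $\mathcal O$. Then $L_2Tu=0$ in $D_0$, and $T1=1$.

We write $\xi\cdot y=\Re(\bar\xi y)$ and $|y|_1=|y_1|+|y_2|$. The root mean square of $f$ over the disc $B(z,r)$ is $[f]_r(z)$. In a given domain, $u\prec e^\varphi$ means that $\|e^{-\varphi}u\|_2^2+\|e^{-\varphi}\nabla u\|_2^2\le1$. For a right-hand side, $f\prec e^\varphi$ means that $f=f_0+\dv f_1$ with $\|e^{-\varphi}f_i\|_2\le1$. Caccioppoli's inequality holds for (\ref{eq}). Meyers' higher integrability of the gradient gives, in the plane, the scale-invariant local sup and H\"older estimates. We use these facts freely.

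\section{Weighted estimates}

Fix a small $\eta>0$. Let $k$ be large and $\delta=k^{-1-\eta}$. Factors $k^C$ will be absorbed into exponential errors without comment. Put
\[
V=\delta^{-1}\min_{c\in\mathbb C}[\gamma-c]_\delta,\qquad d\nu=\delta^{-2}\min_{c\in\mathbb C}[\gamma-c]_{20\delta}^2\,dy,\qquad E(B)=k^{3\eta}(1+\nu(2B)).
\]
When both conductivities occur, $\nu$ is the sum of their measures. For discs $B$ of radius at least $1/k$,
\begin{equation}\label{nu}
\nu(B)\le Ck^{\rho+\eta}|\gamma|^2_{H^s(2B)},\qquad V(z)^2\le C\delta^{-2}\nu(B(z,\delta)),
\end{equation}
where $|\cdot|_{H^s}$ is the Gagliardo seminorm. Let $w$ be a radial mollification of $u$ at scale $\delta$. If $Lu=0$, then for $A\ge1$
\begin{gather}
|\Delta w|\le CV[\nabla u]_\delta,\qquad |u-w|\le Ck^{-c\eta}[u]_{1/k},\label{mol}\\
[\nabla u]_{A\delta}\le CA^{-1}[\nabla u]_{3A\delta}+C[\nabla w]_{2A\delta}.\label{rev}
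\end{gather}
The first bound follows by mollifying $c\Delta u=\dv((c-\gamma)\nabla u)$, where $c$ is the local mean of $\gamma$. The second is the H\"older estimate. For the third, write $u=w+(u-w)$ in Caccioppoli's inequality and use Poincar\'e's inequality.

We need a subharmonic weight whose Laplacian dominates $V^2$. Such a weight may be too steep to be used with (\ref{rev}). The next lemma encloses all its steep points in deep wells, where ellipticity alone suffices.

Let $\sigma=k^{-1-\eta/2}$ and $\Theta=\log^2k$. Call $x$ {\it steep} for $\phi$ if $\max_{|y-x|\le3\sigma}\phi(y)>\phi(x)+6\Theta$. A {\it well} is a bounded component of a set $\{\phi<c\}$.

\begin{lemma}\label{barrier}
Let $1\le|\xi|\le Ck$. Let $\mu_0$ be a measure of mass $n_0\in[1,k^C]$ on a closed disc $B$ of bounded radius. There is a measure $\mu$ on $B$ of mass $n=k^\eta n_0$ with the following property. Let $\phi$ be the average over discs of radius $\sigma$ of
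\[
\phi_0(y)=\xi\cdot y+\int\log|y-x|\,d(\mu_0+\mu)(x).
\]
If $x\in B$ is steep, then all components of $\{\phi<\phi(x)+2\Theta\}$ that meet $B(x,\sigma)$ are wells.
\end{lemma}
\pf Let $\hat\phi(x)$ be the infimum of $\sup\phi$ over paths from $\overline B(x,\sigma)$ to infinity. The function
\[
\Xi(x,\mu)=\min\Big\{\max_{|y-x|\le3\sigma}\phi(y)-\phi(x)-6\Theta,\ \phi(x)+3\Theta-\hat\phi(x)\Big\}_+
\]
is jointly continuous, with the weak topology on measures of mass $n$. We need a $\mu$ with $\Xi(\cdot,\mu)=0$ on $B$. If there is none, the map $\mu\mapsto n\,\Xi\,dx/\int_B\Xi$ has a fixed point by the Schauder--Tychonoff theorem. Both entries of the minimum are then nonnegative on $\operatorname{supp}\mu$. We show that this is impossible.

Near each $x\in\operatorname{supp}\mu$, the gradient of $\phi$ reaches $2\Theta/\sigma$. Hence $(\mu_0+\mu)(B(x,r))\ge r/\sigma$ for some $r\ge\sigma$. By Vitali's lemma, the $k^{\eta/4}\sigma$-neighborhood of $\operatorname{supp}\mu$ is covered by finitely many discs of total radius at most $Cnk^{-1-\eta/4}$. Whenever several of them lie in a disc whose radius does not exceed the sum of theirs, replace them by that disc. At the end the discs are disjoint, and the union $\Gamma$ of their circles has length at most $Cr$ in any disc of radius $r$.

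Replace the measure $\Delta\phi/2\pi$ by at most $k^C$ atoms, moving its mass by a sufficiently small power of $1/k$ and keeping the atoms at distance $k^{-C}$ from $\Gamma$. The new function satisfies $\phi^\sharp\le\phi+1$, and locally $\|\phi^\sharp-\phi\|_1\le k^{-C'}$ with $C'$ as large as we please. For $x\in\operatorname{supp}\mu$, the disc $B(x,4\sigma)$ contains a point where $\phi^\sharp\ge\phi(x)+5\Theta$, and it is joined to infinity within $\{\phi^\sharp\le\phi(x)+4\Theta\}$. So it is not contained in a well of $\phi^\sharp$.

Let $g=2\partial\phi^\sharp$, a rational function. After a small perturbation of $\xi$ and of the atoms, its zeros are simple and the critical values of $\phi^\sharp$ are distinct. All wells lie in a disc of radius $k^C$. At a critical point, the two descending sectors belong to different components of the sublevel set, by the maximum principle. Only one component is unbounded. Thus all zeros and poles of $g$ lie in the closure of the union $W$ of the maximal wells. Each maximal well is simply connected and has one zero of $g$ on its boundary. On a level curve just inside it, $g$ has winding number $-1$. Therefore $\log g$ is single-valued outside $\overline W$. Cauchy's theorem for $g^{1-\theta}$, $0<\theta<1/2$, with the residue taken at infinity, gives
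\begin{equation}\label{res}
cnk^{-\theta}\le\int_\Gamma|g|^{1-\theta}|dy|+\int_{\Gamma'}|g|^{1-\theta}|dy|,
\end{equation}
where $\Gamma'$ is the part of $\partial W$ outside the discs.

We have $\int_\Gamma|g|\le Cn\log k$. By H\"older's inequality, the first term is at most $Cnk^{-\theta-\theta\eta/4}\log k$. The measure $|g||dy|/2\pi$ on $\partial W$ is the balayage of the atoms. An atom coming from $\mu$ is within $6\sigma$ of the boundary of its well. Beurling's estimate for harmonic measure therefore gives $\int_{\Gamma'}|g|\le C(n_0+nk^{-\eta/8})$. On any line the derivative of $\phi^\sharp$ is rational of degree at most $k^C$, so $\partial W$ has length at most $k^{C_1}$ by Crofton's formula. The second term is thus at most $C(nk^{-\eta/8})^{1-\theta}k^{C_1\theta}$. For small fixed $\theta$, this contradicts (\ref{res}).
\qed

A harmonic function $h$ is {\it admissible} if $|\nabla h-\xi|\le|\xi|/2$ for some $\xi$ with $|\xi|\le Ck$.

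\begin{lemma}\label{carl}
Let $B=B(z,r)$, $10/k\le r\le C$, and let $h$ be admissible in the $1/k$-neighborhood $B'$ of $B$.

1) If $u\in H^1_0(B)$ and $Lu\prec e^h$ in $B'$, then $u\prec e^{h+E(B)}$.

2) If $f\prec e^h$, then $Lv=f$ has a solution $v\prec e^{h+E(B)}$ in $B$.

3) Let $|\nabla h-\xi|\le|\xi|/4$, $|\xi|\asymp k$, and $|\nabla b|\le k/\log^2k$. If $Lu=0$ and $|u|\le e^{h+b}$ in $B$, then $\log|u(z)|\le h(z)+\operatorname{mean}_{\partial B}b+E(B)$.
\end{lemma}
\pf A bi-Lipschitz conformal change of variable makes $h$ linear. We may assume that $h=-\xi\cdot y$ with $|\xi|\ge1$. Let $m$ be $1$ plus the convolution of the transplanted measure $\nu|_{2B}$ with $\delta^{-2}e^{-|y|/(A\delta)}$. Then $V^2\le Cm$ near the support of $u$, and $m$ varies by an absolute factor on discs of radius $3A\delta$. Apply Lemma \ref{barrier} on a larger disc with $\mu_0=C_0k^\eta m\,dy$. Near the support, $\Delta\phi\ge cC_0m$. Also $|\phi-\xi\cdot y|\le Cn\log k$ for $|y|\le k^C$, and $n\log k=o(E(B))$.

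Put $I=\int(|u|^2+|\nabla u|^2)e^{2\phi}$. Call a quantity negligible if it is at most $k^Ce^{-\Theta}I+e^{Cn\log k}$. The terms which $Lu$ adds to the first bound in (\ref{mol}) and to (\ref{rev}) are negligible after integration.

Let $x$ be steep, and let $W$ be the union of the wells from Lemma \ref{barrier}. Use Caccioppoli's inequality in $W$ with a cutoff which is a function of $\phi$, equal to $1$ for $\phi\le\phi(x)+\Theta$ and to $0$ on $\partial W$. Its gradient is at most $k^C$. On $\partial W$, and hence in $W$, we have $\xi\cdot y\ge\phi(x)-Cn\log k$, which controls the source. It follows that $e^{2\phi(x)}\int_{B(x,\sigma)}|\nabla u|^2$ is negligible.

Let $x$ be not steep. Since $\phi_0\le\phi$, the function $\phi(x)+6\Theta-\phi_0$ is nonnegative and superharmonic on $B(x,3\sigma)$, with mean at most $6\Theta$. Hence $|\nabla\phi|\le C\Theta/\sigma=o(1/\delta)$ on $B(x,\sigma)$.

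Put $N=\int m|\nabla u|^2e^{2\phi}$. Integrate the square of (\ref{rev}) against $me^{2\phi}$ over the points which are not steep, and fix $A$ large. Up to negligible terms, $N\le C\int m|\nabla w|^2e^{2\phi}$. Now use H\"ormander's inequality
\[
\int\Delta\phi\,|g|^2e^{2\phi}\le2\int|\bar\partial g|^2e^{2\phi}
\]
for the compactly supported functions $g=\partial w$ and $g=\partial\bar w$. With (\ref{mol}) it gives $N\le CN/C_0$, up to negligible terms. So $N$ is negligible if $C_0$ is large. The choice $g=u$ gives $I\le CN$, and 1) follows.

Statement 2) follows from 1) for $-h$ by the Hahn--Banach theorem. For 3), let $P$ be the Poisson extension of $b|_{\partial B}$. At distance at least $1/k$ from $\partial B$ we have $|\nabla P|=o(k)$, and within $5/k$ of $\partial B$ we have $|P-b|\le1$. Apply 1) with the weight $h+P$ to $u$ cut off in this layer.
\qed

Let $D$ be a disc of fixed radius and $x_0\in D$. Call $\ee(y)=e_0(1+|y-x_0|^2/r^2)$ an {\it error profile} if $e_0\log^5k\le kr^2$ and $E(B(x_0,r'))\le e_0r'^2/r^2$ for all $r'\ge r$. Below, convex weights have gradient $O(k)$. Either $h=0$, or $h$ is harmonic in $4D$ and both $|\nabla h-\xi|$ and the gradients of the convex weights are at most $|\xi|/5$, with $|\xi|\asymp k$.

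\begin{lemma}\label{dec}
1) If $\varphi$ is convex and $f\prec e^{h+\varphi}$, then $Lv=f$ has a solution $v\prec e^{h+\varphi+C\ee}$ in $D$.

2) Let $\varphi=\varphi_1(y_1)+\varphi_2(y_2)$ be convex and $0\le j\le\log^3k$. A solution $u\prec e^{h+\varphi+j\ee}$ is a sum of at most $Ck^2$ solutions $u_i\prec\exp(h+l_i+(j+\log^2k)\ee)$, where the $l_i$ are supporting affine functions of $\varphi$.
\end{lemma}
\pf 1) Split $f$ into pieces supported in discs $B(x,1/k)$. Put $r_x=\max(r,|x-x_0|)$. Solve for each piece in $B(x,r_x)$ by Lemma \ref{carl}, with the weight $h+l$, where $l$ supports $\varphi+C_1\ee$ at $x$. The loss is $e^{C\ee(x)}$. Cut the solution off outside $B(x,r_x/2)$. There $l\le\varphi+C_1\ee-C_1\ee(x)/8$. For large $C_1$, the sum of the cutoff errors has at most half the norm of $f$ in the weight $h+\varphi+C_1\ee$. Iteration gives $v$.

2) Let $c$ be the midpoint of the interval of slopes of $\varphi_1$, attained at $y_1=a$. Let $\varphi_1^\pm$ be the suprema of the supporting lines with slopes $\ge c$ and $\le c$. Then $\varphi_1=\varphi_1^\pm$ for $\pm(y_1-a)\ge0$, and $\min(\varphi_1^+,\varphi_1^-)$ is affine. Let $\chi(y_1)$ be a smoothed step of width $1/k$ at $a$. Solve $Lv=L(\chi u)$ by 1), with this affine function in place of $\varphi_1$. Then $u=(\chi u-v)+((1-\chi)u+v)$, and the terms obey the bounds with $\varphi_1^\pm$ and $j+C$. After $O(\log k)$ rounds in each variable, the intervals of slopes have length at most $1$.
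\qed

\section{Derivation of the local operator $T$}

\begin{lemma}\label{local}
There is $\beta>0$ such that, for small discs in $D_0$,
\begin{equation}\label{order}
|Tu(z)|\le\exp(Cd^{-\beta})\sup_{B(z,d)}|u|.
\end{equation}
The map $T$ extends to $L_1$-solutions on arbitrary open subsets of $D_0$. The extension takes values in $L_2$-solutions, commutes with restrictions and satisfies (\ref{order}).

Let $u$ be an $L_1$-solution in $B(z,d)$, and $u'$ one in an annular neighborhood $\mathcal N\Subset B(z,d/4)$ of a Jordan curve. If $\chi$ has compact support and $\operatorname{supp}\nabla\chi\subset\mathcal N$, then
\begin{equation}\label{flux}
Q_2(Tu,Tu')=Q_1(u,u'),\qquad Q_j(u,u')=\int\gamma_j(u'\nabla u-u\nabla u')\cdot\nabla\chi .
\end{equation}
\end{lemma}
\pf Fix $\vartheta\in(\rho,1)$. For small $\eta$, all losses of section 3 on $D_0$ are $\exp(o(k^\vartheta))$. The function $Tu-u$ has compact support, and $L_2(Tu-u)=\dv((\gamma_1-\gamma_2)\nabla u)$. By Lemma \ref{carl}, $T$ preserves linear weights up to such a loss. By Lemma \ref{dec}, it also preserves the weights $k|y-z|_1$.

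Let $u$ be a solution in $B(z,d)$ with $|u|\le1$. Let $\chi_0$ be a cutoff in this disc, equal to $1$ on $B(z,d/2)$. Put $k_j=2^jk$, where $k^{1-\vartheta}d$ is large. Solve $Lv_j=L(\chi_0u)$ in $D_0$ with the weight $k_j|y-z|_1-k_jd/2$. The solutions $u_j=\chi_0u-v_j$ converge to $u$ on $B(z,d/4)$, and
\begin{equation}\label{series}
u_0\prec\exp(k|y-z|_1+k^\vartheta),\qquad u_{j+1}-u_j\prec\exp(k_{j+1}|y-z|_1-k_jd/3).
\end{equation}
If $u$ is a solution in all of $D_0$, then $u-u_j$ also obeys the second bound for large $j$, so $Tu_j(z)\to Tu(z)$. Summation gives (\ref{order}). For a local solution, define $Tu=\lim Tu_j$ near $z$. By (\ref{order}), the limit does not depend on the approximating sequence.

In (\ref{flux}) we may now assume that $u$ is a solution in $D_0$. Cut $u'$ off in $\mathcal N$ and solve the Dirichlet problem in $D_0$ separately for the inner and outer cutoff errors. This splits $u'$ near $\operatorname{supp}\nabla\chi$ into two solutions. One extends inside the curve, and for it both sides vanish. The other extends outside the curve. For it we can move $\operatorname{supp}\nabla\chi$ outside $\overline{\mathcal O}$, where $T$ is the identity and $\gamma_1=\gamma_2$.
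\qed

\section{Analysis of the growth of $T$}

Let $\mathcal M(z,d)\ge0$ be the logarithm of the best constant in (\ref{order}). For almost every $z^\circ\in\mathcal O$, the maximal function theorem gives
\begin{equation}\label{typ}
|\gamma_j|^2_{H^s(B(z^\circ,R))}\le C(z^\circ)R^2 .
\end{equation}
{\it We assume that $\mathcal M(z^\circ,d)\to\infty$ as $d\to0$ at such a point.} A contradiction will be reached in section 8.

Fix a small $c>0$ and start from $(z,d)=(z^\circ,d_0)$. Replace $(z,d)$ by $(z',d')$ whenever
\[
d'\le d,\qquad|z'-z|\le\mathcal M(z,d)^cd,\qquad\mathcal M(z',d')d'^{2\beta}>2\mathcal M(z,d)d^{2\beta}.
\]
The quantity $\mathcal Md^{2\beta}$ stays between $d_0^{2\beta}$ and $Cd^\beta$. So the process stops after $O(\log(1/d_0))$ steps, each of length at most $Cd_0^{1-c\beta}$, and $d\ge d_0^2/C$. At the final pair put $M=\mathcal M(z,d)$ and $k=M^{1+c}$. Take $z$ as the origin and $M^cd$ as the unit of length. By (\ref{typ}), the squared seminorms of the rescaled conductivities on $B(0,40)$ are at most $Cd_0^{2-4c\beta-2\rho}\to0$. From now on $\nu$ is restricted to $B(0,20)$.

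Letting $d_0\to0$, we get a sequence of problems with $k\to\infty$ and
\begin{equation}\label{blow}
\mathcal M(0,M/k)=M,\qquad\mathcal M(z,d)\le2M\Big(\frac M{kd}\Big)^{2\beta},\quad|z|\le1,\ d\le M/k .
\end{equation}
We pass to subsequences freely. Put $\epsilon=(M/k)^{1/4}$, and define $\eta$ by $\epsilon=k^{-100\eta}$. If $c$ is small, then $k^\rho\le k\epsilon^{10}$. Thus $\nu(\mathbb C)\le k^{1+\eta}\epsilon^{10}$, and all losses of section 3 on fixed discs are at most $\exp(k\epsilon^9)=\exp(M\epsilon^5)$.

For $\zeta=(z,\xi)$ with $|z|\le3/4$, let $\varphi_\zeta(y)=\xi\cdot(y-z)+|y-z|^2/2$ and
\[
\Psi(\zeta)=\log\sup\{|Tu(z)|:\ L_1u=0,\ u\prec e^{k\varphi_\zeta}\text{ in }B(0,1)\}.
\]
This function is continuous. Optimizing $d$ in (\ref{blow}), we get
\begin{equation}\label{sub}
\Psi(z,\xi)\le CM(1+|\xi|)^{2\beta/(2\beta+1)} .
\end{equation}

\begin{lemma}\label{circle}
There are circles $\{z_*\}\times\{|\xi|=R\}$, with $|z_*|\le1/10$ and $1000\le R\le C$, and functions $G=O(M)$ on them, such that at each point $\zeta=(z_*,\xi)$ of the circle
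\begin{gather}
G(z_*,\xi)+G(z_*,-\xi)\ge c_1M,\qquad c_1>0,\label{gap}\\
\Psi(\zeta')\le G(\zeta)+CM(\epsilon+|\zeta'-\zeta|)\log k\quad\text{for all }\zeta',\label{flat}
\end{gather}
and $\Psi\ge G(\zeta)$ somewhere in $B(\zeta,C\epsilon)$.
\end{lemma}
\pf {\it Step 1: $\Psi(0,\xi)\ge cM$ for some $\xi$ with $1\le|\xi|\le C$.} Take $u$ nearly extremal for $\mathcal M(0,M/k)$. Expand it by (\ref{series}) on the unit disc, and split the terms into plane waves by Lemma \ref{dec}. By (\ref{sub}), the terms with large $j$ contribute $o(1)$ to $Tu(0)$. The others consist of $k^C$ solutions $\prec e^{k\xi\cdot y+o(M)}$ with $|\xi|\le C$. It remains to remove the frequencies $|\xi|<1$.

Let $v$ be such a term, and let $e_1,\dots,e_4$ be the vertices of $[-2,2]^2$ in cyclic order. Take a partition of unity $\chi_i$ at scale $1/k$ adapted to the sectors between $e_i$ and $e_{i+1}$. Then $L(\chi_iv)=f_{i+1}-f_i$, where $f_i$ is supported within $C/k$ of the ray through $e_i$. Solve $Lv_i=f_i$ with the weight $k(\xi+e_i)\cdot y$. The solutions $\chi_iv-v_{i+1}+v_i$ add up to $v$ and have the weights $k\xi\cdot y+k\max(e_i\cdot y,e_{i+1}\cdot y)+o(M)$. Their plane waves have frequencies of modulus at least $1$.

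{\it Step 2: a mean value inequality.} Let $K=M\epsilon^{-1/2}$, and let $\Psi^*$ be the least $K$-Lipschitz majorant of $\max(\Psi,-M\log k)$. Note that $K^2/k=M\epsilon^3$. If $u\prec\exp(k\xi\cdot(y-z)+C_1k|y-z|^2)$ is a solution in a fixed small disc about $z$, then
\begin{equation}\label{le}
\log|Tu(z)|\le\Psi^*(z,\xi)+CM\epsilon^3.
\end{equation}
Indeed, cut $u$ off and correct it to a solution in the unit disc, using the weight with $2C_1$. Near $z$ the correction is smaller by $e^{-ck}$, and by (\ref{blow}) it can be ignored. The corrected solution is a sum of plane waves of frequencies $\xi+\omega$ and sizes $\exp(-k|\omega|^2/(8C_1)+CM\epsilon^5)$. This gives (\ref{le}).

Fix a real $c$ and $\zeta=(z,\xi)$ in a compact subset of $\{|z|<1/2,\ \xi\ne0\}$. Let $h=\xi\cdot(y-z)+\frac c2\Re(y-z)^2$. Since $\varphi_\zeta\le h+C|y-z|^2$, Lemma \ref{dec} splits any $u\prec e^{k\varphi_\zeta}$, on a small disc about $z$, into terms with the weights $k(h+\omega\cdot(y-z)-|\omega|^2/(4C))+M\epsilon^5$. Estimate the image of each term on $B(z,r)$, $r\le\epsilon$, by (\ref{le}), and apply Lemma \ref{carl}, 3). We obtain
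\begin{equation}\label{mv}
\Psi(\zeta)\le\operatorname*{mean}_{|y|=r}\Psi^*(z+y,\xi+c\bar y)+CM\epsilon^3 .
\end{equation}
For $r<10/k$ this is trivial. The right side is $K$-Lipschitz, so $\Psi$ can be replaced by $\Psi^*$ on the left.

{\it Step 3: choice of the circle.} Let $G$ be $\Psi^*$ averaged over $(y,\bar y)$ and then over $(y,-\bar y)$, each time with the probability density proportional to $\log^+(\epsilon/|y|)$. The Laplacian of this density is $4\epsilon^{-2}$ times the difference of the circular mean and the delta function. The two planes are orthogonal. Hence (\ref{mv}) gives $\Psi^*\le G+CM\epsilon^3$ and $\Delta_\zeta G\ge-CM\epsilon$.

By Step 1 and Hartogs' lemma, $G/M$ converges in $L^1_{\rm loc}$ to a subharmonic function $\Phi$ which is positive at some $(0,\xi)$. It extends across $\xi=0$ and obeys the bound from (\ref{sub}). Inequality (\ref{mv}) with $\pm c$ gives $(\Delta_z+c^2\Delta_\xi)\Phi\ge0$ for every $c$, so $\Delta_\xi\Phi\ge0$. Thus, for a set of $z\in B(0,1/10)$ of positive measure, $\Phi(z,\cdot)$ is subharmonic of order less than $1$ and is somewhere positive.

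The sum $J=\Phi(z,\xi)+\Phi(z,-\xi)$ is a subharmonic function of $\xi^2$ of order less than $1/2$. If it is constant, then $\Phi(z,\cdot)$ is harmonic, hence a positive constant. Otherwise $\inf_{|\xi|=R}J>0$ for a set of $R$ of positive lower logarithmic density, by Barry's form of the $\cos\pi\rho$ theorem \cite[Ch.~6]{hayman}. So $J\ge2c_1$ on the circles from a bounded set $\mathcal A$ of pairs $(z,R)$, $R\ge1000$, of positive measure.

Let $\mu$ be the Riesz measure of $G/M+|\zeta|^2$ near these circles. Its mass is bounded. By Vitali's lemma, the circles containing a point $\zeta$ with $\mu(B(\zeta,r))>C_2r^3$ for some $r$ form a set of measure at most $C/C_2$. For large $C_2$ we can choose a circle from $\mathcal A$ outside this set, on which also $G/M-\Phi\to0$ in $L^1$. For $\zeta$ on it, the Riesz representation in $\mathbb R^4$ gives
\[
G(\zeta')\le G(\zeta)+CM|\zeta'-\zeta|\log(1/|\zeta'-\zeta|),\qquad|\zeta'-\zeta|\le1/10 .
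\]
So $G/M$ is equicontinuous on the circles, and (\ref{gap}), (\ref{flat}) follow. Finally, $\Psi^*\ge G(\zeta)$ at some point of $B(\zeta,C\epsilon)$. Since $K\gg M\log k$, inequality (\ref{flat}) shows that this value of $\Psi^*$ comes from a value of $\Psi$ within distance $C\epsilon$.
\qed

\section{Analysis of contact points}

A point $\zeta_0=(z_0,\xi_0)$ is a {\it contact point} with opening $\lambda$ and slope $p=(p_1,p_2)$ if
\[
\Psi(\zeta)\le A(\zeta)+\lambda|\zeta-\zeta_0|^2\quad\text{for all }\zeta,\qquad A(\zeta)=\Psi(\zeta_0)+kp\cdot(\zeta-\zeta_0).
\]
Our contact points will lie near the circle and have $p=o(1)$, $\lambda\le k\epsilon^{1/3}$. Put $x_0=z_0+p_2$ and $\xi_1=\xi_0+p_2$. In this section $L_1$-solutions and their weights are written in a coordinate $y$ centered at $x_0$. Let
\[
\mathcal Tu(y)=\exp\big(-\Psi(\zeta_0)+k\xi_0\cdot p_2+k|p_2|^2/2-kp_1\cdot y\big)\,Tu(z_0+y).
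\]
If $u\prec e^{k\varphi}$ and $D^2\varphi\le I$, comparison of $\varphi$ with its tangent paraboloid at $y$ gives
\begin{equation}\label{model}
\log|\mathcal Tu(y)|-k\varphi(y)\le(\Psi-A)(\zeta)\le\lambda|\zeta-\zeta_0|^2,\qquad\zeta=\zeta_0+(y,\nabla\varphi(y)-\xi_1).
\end{equation}

Call a radius $r=o(1)$ {\it allowed} if $E(B(x_0,r'))+E(B(z_0,r'))\le\lambda r'^2/\log^{10}k$ for all $r'\ge r$. A {\it beam} is a function $h=(\xi_1+\omega)\cdot y+\frac c2\Re y^2$ with $|\omega|\le Cr$ and $|c|\le1/2$. It is {\it attained at $y_1$ with loss $a$} if some solution $u\prec e^{kh+C\lambda|y|^2}$ has $|\mathcal Tu(y_1)|\ge e^{kh(y_1)-a}$.

\begin{lemma}\label{har}
Let $r$ be allowed and $m=\lambda r^2$.

1) Let $|\zeta-\zeta_0|\le Cr$ and $(\lambda/k)^{1/2}\log^3k\le\theta\le1$. Then $\Psi\ge A-Cm\log^2(2/\theta)$ somewhere in $B(\zeta,\theta r)$.

2) Let $c\in\{0,1/4\}$, $|\omega|\le Cr$ and $a=m\log^4k$. After a change of $\omega$ by at most $Cr(a/kr^2)^{3/4}$, the beam is attained with loss $a$ at a point $|y_1|\le C'r$.
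\end{lemma}
\pf We use two operations on a beam $h$ attained at $y_1$ with loss $a\ge m$.

{\it Sliding.} For $|y_2|\le Cr$, the beam is attained in $B(y_2,\theta r)$ with loss $Ca\log(2/\theta)$. Indeed, by (\ref{model}), $f=\log|\mathcal Tu|-kh\le Cm$ for $|y|\le Cr$. Choose $R\asymp r$ with $R\ge4|y_1-y_2|$, and put $l=\log(|y-y_2|/R)$. Consider
\[
f-nl+ml^2/\log^2k,\qquad\theta r/2\le|y-y_2|\le2R .
\]
The mean of $l^2$ over the circle of radius $|y-y_2|/4$ about $y$ exceeds $l^2(y)$ by an absolute constant. So Lemma \ref{carl}, 3) excludes a maximum in $\theta r\le|y-y_2|\le R$. If $f\le-n\log(2R/\theta r)$ on $B(y_2,\theta r)$, it follows that $f(y_1)\le Cm-n\log4$. This is false when $n$ is a large multiple of $a$.

{\it Turning.} Let $h'$ be tangent to $h$ at $y_1$, with $|c'-c|\le\kappa\le2$. Then $h\le h'+\kappa|y-y_1|^2/2$. Apply Lemma \ref{dec} with the harmonic part $kh'$ and $e_0=m/\log^2k$. The terms have the weights
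\[
k\big(h'+\omega\cdot(y-y_1)-|\omega|^2/(2\kappa)\big)+C\lambda(r^2+|y|^2).
\]
By (\ref{model}), those with $|\omega|>C(a\kappa/k)^{1/2}$ cannot account for $\mathcal Tu(y_1)$. Hence $h'$, with its frequency changed by at most $C(a\kappa/k)^{1/2}$, is attained at $y_1$ with loss $Ca$.

Turning applies in the same way, with $\kappa=2$, to a nearly extremal solution for $\Psi(\zeta_0)$. It gives a beam with any prescribed $c$ and with $|\omega|\le C(m/k)^{1/2}$, attained at $0$ with loss $Cm$. To reach a prescribed beam with $c\in\{0,1/4\}$, start with $c+1/4$, slide to the point where the gradients of the two beams agree, and turn. The error in $\omega$ is $O(\theta r+(a/k)^{1/2})$, where $a$ is the current loss. One more slide and (\ref{model}) prove 1).

For 2), slide with $\theta=(\lambda/k)^{1/2}$. The error in $\omega$ is then at most $\kappa r$, where $\kappa=C(a/kr^2)^{1/2}$. Turn to $c+\kappa$, slide by $O(r)$ to cancel this error, and turn back. The remaining error is $O((a\kappa/k)^{1/2})$.
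\qed

Put
\[
t=M/\log k,\qquad\ell=(t/k)^{1/2},\qquad\lambda_0=k\epsilon^{1/2},\qquad\ell_1=k^{-1/2+27\eta}.
\]
Thus $\lambda_0\ell_1^2=k^{4\eta}$, and
\begin{equation}\label{few}
k^{4\eta}\ell_1^2\,\nu(\mathbb C)\le\epsilon^9=o(\ell^2),\qquad \ell_1=o(\ell).
\end{equation}
Let $\zeta_*=(z_*,\xi_*)$ be any point of the circle and $G_*=G(\zeta_*)$. We call $B(\zeta_*,10\ell)\subset\mathbb R^4$ a {\it cell}. ``Most points'' will mean all points outside a set of relative measure $o(1)$. Since $\zeta_*$ may depend on $k$ arbitrarily, such statements are uniform along the circle.

\begin{lemma}\label{savin}
Most points of a cell are within $4\ell_1$ of $(z_0,\xi_0+p_1+p_2)$, where $\zeta_0$ is a contact point with
\[
\lambda\le\lambda_0\log k,\quad p=o(\ell),\quad\Psi(\zeta_0)=G_*+o(t),
\]
\begin{equation}\label{mor}
\nu(B(x_0,r))+\nu(B(z_0,r))\le k^{-4\eta}r^2/\ell_1^2
\end{equation}
for all $r\ge\ell_1$.
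\end{lemma}
\pf Maximize $\Psi-\lambda|\zeta-\zeta_*|^2$ with $\lambda=M\epsilon^{-1}\log k$. By Lemma \ref{circle}, this gives a contact point within $C\epsilon$ of $\zeta_*$, and the radius $\epsilon$ is allowed. By Lemma \ref{har}, $\Psi\ge G_*-CM\epsilon\log^3k$ somewhere in $B(\zeta_*,\ell)$. Since $\lambda_0\ell^2\gg M\epsilon\log^3k$, maximizing $\Psi-\lambda_0|\zeta-\zeta_*|^2$ gives a contact point within $2\ell$ of $\zeta_*$.

Let $\lambda_j=C_1^j\lambda_0\le\lambda_0\log k$. Let $A_j$ be the set of contact points with opening $\lambda_j$ in $\overline B(\zeta_*,30\ell)$, each taken with a slope. Let $r(\zeta_0)$ be the least radius $\ge\ell_1$ beyond which (\ref{mor}) holds. It is allowed, and it is $o(\ell)$ by (\ref{few}). For $\zeta,\zeta'\in A_j$,
\begin{equation}\label{lip}
k|p-p'|\le C\lambda_jR,\qquad R=\max(|\zeta-\zeta'|,r(\zeta)).
\end{equation}
Indeed, let $A$ be the affine function of $\zeta$. The two contact inequalities give $\Psi-A\le k(p'-p)\cdot(\,\cdot-\zeta')+C\lambda_jR^2$ on $B(\zeta',2R)$. Lemma \ref{har} gives $\Psi-A\ge-C\lambda_jR^2$ at some point within $R/2$ of $\zeta'-R(p'-p)/|p'-p|$. This proves (\ref{lip}). Comparison with the initial point of $A_0$ now gives the bounds on $p$ and $\Psi(\zeta_0)$.

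Let $F_j$ be the union of the balls $B(\zeta,r(\zeta))$, $\zeta\in A_j$. Let $\Omega$ be the union of the doubled balls over all $j$. Take $\zeta_1$ in the cell outside $\Omega$, and a nearest point $\zeta\in A_j$, at distance $R$. Then $B(\zeta_1,R/2)$ misses $F_j$. For $\zeta_2\in B(\zeta_1,R/100)$, maximize $\Psi-A-\lambda_{j+1}|\cdot-\zeta_2|^2$. If $C_1$ is large, Lemma \ref{har} places the maximum in $B(\zeta_1,R/4)$. It is a point of $A_{j+1}$, and its ball lies in $B(\zeta_1,R/2)$ or covers a fixed fraction of it. By (\ref{lip}), the vertices $\zeta_2$ whose maxima fall into $B(\zeta',5r(\zeta'))$, where $\zeta'$ is one of these maxima, form a set of diameter $O(r(\zeta'))$. Vitali's lemma gives $|F_{j+1}\cap B(\zeta_1,R/2)|\ge cR^4$.

A second use of Vitali's lemma shows that the part of the cell outside $\Omega$ has measure at most $C|F_{j+1}\setminus F_j|$. The number of indices $j$ tends to infinity. Hence $\Omega$ contains most of the cell.

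Among the balls with $r(\zeta)>\ell_1$ choose a disjoint Vitali subfamily. For each of them, equality holds in (\ref{mor}) at $r=r(\zeta)$. By (\ref{lip}), the balls of half the radius remain disjoint when their centers $(z_0,\xi_0)$ are moved to $(x_0,\xi_0)$. Each ball, before or after this move, projects into the planar set where the maximal function of $\nu$ exceeds $ck^{-4\eta}\ell_1^{-2}$. By (\ref{few}), their total measure is $o(\ell^4)$.

Thus the $3\ell_1$-neighborhood of an $\ell_1$-separated set of contact points with $r(\zeta)=\ell_1$ covers most of the cell. On this set $p_1+p_2$ has Lipschitz constant $o(1)$. Extend it with the same constant. Then $\zeta\mapsto\zeta+(0,p_1+p_2)$ is $(1+o(1))$-bi-Lipschitz and moves the points of the cell by $o(\ell)$. The lemma follows.
\qed

\section{Solutions with a peak and their type}

Call a disc $B$ {\it clean} if $\nu(2B)\le Ck^{-4\eta}$, and a point $z$ clean if $B(z,\ell_1)$ is clean. By (\ref{few}), most points of $B(z_*,10\ell)$ are clean. In a clean disc, (\ref{nu}) gives $\int_BV(y)|z-y|^{-1}dy\le k^{-3\eta/2}$. Hence the mollification $w$ of a solution $v$ satisfies
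\begin{equation}\label{kato}
|\Delta w(y)|\le kV_1(y)\sup_{B(y,2\delta)}|v|,\qquad\sup_z\int_B\frac{V_1(y)}{|z-y|}\,dy\le Ck^{-\eta/2},
\end{equation}
with $V_1=Ck^\eta V$. In particular, $|\nabla w(y)|\le Ck\sup_{B(y,1/k)}|v|$.

\begin{lemma}\label{amp}
1) Let $|\nabla\psi|\asymp k$ and $|D^2\psi|\le Ck$. Solutions of unit norm in $L^2(B(0,1/2),e^{-2\psi})$ satisfy $|v|^2e^{-2\psi}\le Ck+\mathcal V$ on $B(0,1/4)$, where $\mathcal V$ is independent of $v$ and $\int\mathcal V=o(t)$.

2) Let $z$ be clean, $|\xi|\asymp1$, $y'=y-z$ and $Y=\sqrt k\,y'$. Let $v$ be solutions with $ve^{-k\xi\cdot y'}$ bounded in $L^2_{\rm loc}(dY)$. Along a subsequence, locally uniformly in $Y$,
\begin{equation}\label{wkb}
v=f(Y)e^{k\bar\xi y'}+g(Y)e^{k\xi\bar y'}+o(e^{k\xi\cdot y'}),
\end{equation}
where $f$ and $\bar g$ are entire. The gradient is obtained by differentiating the exponentials, with an error $o(ke^{k\xi\cdot y'})$ in $L^2_{\rm loc}(dY)$.
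\end{lemma}
We call $(f,g)$ the {\it amplitude} of $v$ at $(z,\xi)$.

\medskip
\pf Faddeev's fundamental solution $\frac1{2\pi}\Re\operatorname{Ei}(k\bar\xi y)$ of $\Delta$ is bounded by $Ce^{k\xi\cdot y}/(k|y|)$. Use it, with $k\xi=\nabla\psi(z)$, to represent $w$ cut off on $B(z,k^{-1/2})$. By (\ref{mol}) and Caccioppoli's inequality, $S=|v|e^{-\psi}$ satisfies
\[
S(z)\le C\sqrt k+C\widetilde V(z)+Ck^{-c\eta}\sup_{B(z,1/k)}S,\qquad\widetilde V(z)^2=\int\frac{d\nu(y)}{(\delta+|z-y|)^2}.
\]
Trivially $S\le Ck$. A bounded number of iterations gives $S\le C\sqrt k+Ck^\eta\widetilde V$, which proves 1).

In 2), use (\ref{kato}) in place of $\widetilde V$. The same iteration shows that $ve^{-k\xi\cdot y'}$ is locally bounded in $Y$. By (\ref{kato}) and the Cauchy--Pompeiu formula, the bounded functions $k^{-1}e^{-k\bar\xi y'}\partial w$ and $k^{-1}e^{-k\bar\xi y'}\partial\bar w$ are within $o(1)$ of holomorphic ones. Apply Montel's theorem, and integrate $dw$ in the direction $-\xi$ over a length $A/k$ with $A\to\infty$ slowly. This gives (\ref{wkb}). On bounded sets of $Y$, cleanliness makes $[\gamma-c]_{1/k}$ uniformly $o(1)$ for a constant $c$, because the mollified $\gamma$ has gradient $O(V)$. So Caccioppoli's inequality on discs of radius $1/k$ gives the statement on the gradient.
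\qed

\begin{lemma}\label{df}
Let $B$ be a clean disc of radius $r\asymp\ell_1$. Let $h$ be harmonic with $|\nabla h-\xi|\le|\xi|/4$, $|\xi|\asymp k$. Let $v$ be a solution with $|v|\le e^{h+a}$ in $B$ and $|v|\ge e^{h-a}$ at some point of $B/10$, where $a\ge1$. Put $W(z)=\sup_{B(z,1/k)}|v|e^{-h}$ and $\kappa=\sqrt k/\log k$. For $z\in B/10$ outside a set of area $C(a/\kappa)^2$,
\[
W(y)\le C_1W(z)e^{\kappa|y-z|},\qquad y\in B/2 .
\]
\end{lemma}
\pf Otherwise there are $n=\lceil C_2a\rceil$ exceptional points $z_j$ at mutual distances at least $C_2\sqrt n/\kappa$, with $C_2$ large. Put
\[
P(y)=\prod\frac{y-z_j}r,\qquad q(y)=\prod\frac{\max(|y-z_j|,2/\kappa)}r,\qquad S=\sup_B\frac{|v|e^{-h}}q .
\]
The separation gives $\sum_j1/\max(|y-z_j|,2/\kappa)\le\kappa$. So $\log q$ is $\kappa$-Lipschitz, and $W(z_j)\le CC_1^{-1}Sq(z_j)$.

Let $h=\Re H$ with $H$ holomorphic. Let $g$ be $k^{-1}e^{-H}\partial w$ or $k^{-1}e^{-H}\partial\bar w$. Apply the Cauchy--Pompeiu formula to $g/P$ on $0.9B$, at points of $0.8B$ at distance at least $4/\kappa$ from all $z_j$. Each residue is at most $CS/(C_1\kappa)$. The area integral is $o(S)$ by (\ref{kato}), and the boundary integral is at most $Ce^a2^n$. Thus
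\[
|g|\le\big((C/C_1+o(1))S+Ce^a2^n\big)q .
\]
The same formula for $g$ extends this bound to the discs $B(z_j,4/\kappa)$. Integrate $dw$ as in Lemma \ref{amp}, and note that $q\ge2^{-n}$ outside $0.7B$. For large $C_1$ we get $S\le Ce^a2^n$. But $q\le5^{-n}$ on $B/10$, so $S\ge e^{-a}5^n$. This is a contradiction.
\qed

Let $\alpha=10^{-4}$, $H_0=0$, $H_1=\Re y^2/8$ and $q=y_1^2/4+10\alpha y_2^2$. Let $(z,\xi)$ lie in the cell, $y'=y-z$, and $v=Tu$ with $u$ a solution in the unit disc. We call $v$ an {\it image} at $(z,\xi)$ if
\[
u\prec e^{-G_*+Ct+k(\xi\cdot y'+q(y'))},\qquad\sqrt k\,\|ve^{-k(\xi\cdot y'+q(y'))}\|_{L^2(B(0,1/2))}\le C.
\]
We call $v$ a {\it peak} of shape $H_i$ if $\sup_{B(z,1/k)}|v|\ge1$ and
\[
u\prec e^{-G_*+t+k(\xi\cdot y'+H_i(y')+\alpha|y'|^2)},\qquad|v|\le Ce^{k(\xi\cdot y'+H_i(y')+o(1)|y'|^2)}\ \text{ on }B(0,1/2).
\]
Peaks are images.

\begin{lemma}\label{peak}
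Peaks of both shapes exist at most points of each cell.
\end{lemma}
\pf Take a contact point from Lemma \ref{savin}. Apply Lemma \ref{har}, 2) with $r=\ell_1$, for $\omega$ in a net of mesh $o(k^{-1/2})$. Here $a\le k^{5\eta}$ and $kr^2=k^{54\eta}$, so the error in $\omega$ is $o(k^{-1/2})$. By (\ref{model}) and (\ref{mor}), Lemma \ref{df} applies to $\mathcal Tu$ on a disc of radius $C\ell_1$. Its exceptional set has area $o(\ell_1^2)$. At any other point $z$, normalize $Tu$ by its maximum on $B(z,1/k)$.

Lemma \ref{df} gives the required bound on $Tu$ in half of the disc. It also gives $W(z)\ge\exp(-o(k\ell_1^2))$, so (\ref{model}) gives the bound outside. Since $k|p|^2$, $k\ell_1^2$ and $\Psi(\zeta_0)-G_*$ are $o(t)$, the bound on $u$ holds as well. The frequency of the peak is $\xi_0+p_1+p_2+\omega+c\,\overline{(z-z_0)}$, and it can be changed by $o(k^{-1/2})$. Fubini's theorem completes the proof.
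\qed

By Lemma \ref{peak} and a diagonal argument, most points $(z,\xi)$ of a cell are {\it regular} in the following sense. The point $z$ is clean, and peaks of both shapes exist at $(z,\pm\xi)$. Moreover, for each fixed $A$, they exist at most points of the balls of radius $Ak^{-1/2}$ about $(z,\pm\xi)$. At $-\xi$ we use the opposite cell and its value of $G$.

\begin{lemma}\label{type}
Each regular point has a type $\tau=\pm1$ with the following property. Along sequences of points of type $+1$, all images have amplitudes $(f,0)$. Along sequences of type $-1$, they have amplitudes $(0,g)$. For large $k$,
\begin{equation}\label{odd}
\tau(z,-\xi)=-\tau(z,\xi).
\end{equation}
\end{lemma}
\pf Let $Tu$ be an image at $(z,\xi)$, and $Tu'$ a peak of shape $H_1$ within $O(k^{-1/2})$ of $(z,-\xi)$, normalized at $z$. Let their amplitudes be $(f,g)$ and $(f',g')$. We claim that
\begin{equation}\label{iso}
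\bar\xi\int_{\mathbb R}(ff')(ix)\,dx+\xi\int_{\mathbb R}(gg')(ix)\,dx=0 .
\end{equation}
Take $z$ as the origin and put $r=1/20$. Let $\mathcal N$ be the $r/100$-neighborhood of the boundary of the rectangle $[0,r/10]\times[-r,r]$. Then $q\le r^2/200$ on $\mathcal N$. Along the left side, let $\chi_0(y_2)$ equal $1$ for $|y_2|\le r/2$ and $0$ for $|y_2|\ge3r/4$. Let $\chi_0=0$ on the rest of $\mathcal N$. In $\mathcal N$ we have $L(\chi_0u')\prec\exp(-k\xi\cdot y-kr^2/40+o(k))$. By Lemma \ref{carl}, a correction of the same size turns $\chi_0u'$ into a solution $\tilde u$ in $\mathcal N$.

Apply (\ref{flux}) to $u,\tilde u$, where $\chi$ is the indicator of the rectangle smoothed at scale $k^{-1/2}$. By (\ref{gap}) and $t=o(M)$, we have $|Q_1(u,\tilde u)|\le e^{-c_1M/2}$. By (\ref{blow}), up to $O(e^{-ck})$ only the part $|y_2|\le r/3$ of the left side contributes to $Q_2$, and there $T\tilde u$ can be replaced by $Tu'$. The integrand has Gaussian decay in $Y_2$ in the mean. Insert (\ref{wkb}). The mixed products oscillate and vanish in the limit. So $k^{-1/2}Q_2$ tends to a nonzero multiple of the left side of (\ref{iso}). The claim is proved.

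By regularity and Liouville's theorem, along a subsequence we have peaks with nonzero amplitudes
\[
(a_\kappa e^{\kappa Y},\,b_\kappa\overline{e^{\kappa Y}})\ \text{ at }(z,\xi),\qquad(a'_\kappa e^{\kappa Y+Y^2/8},\,b'_\kappa\overline{e^{\kappa Y+Y^2/8}})\ \text{ at }(z,-\xi),
\]
for all $\kappa\in\mathbb Q+i\mathbb Q$. For these, (\ref{iso}) reads
\[
\bar\xi a_\kappa a'_{\kappa'}e^{-2(\kappa+\kappa')^2}+\xi b_\kappa b'_{\kappa'}\overline{e^{-2(\kappa+\kappa')^2}}=0 .
\]
If one amplitude had two nonzero components, all of them would. Then $\exp(8i\Im\kappa\kappa')$ would be a function of $\kappa$ times a function of $\kappa'$, which it is not. So each amplitude has exactly one nonzero component. The relation then shows that either all $a'_\kappa$ vanish or all $b'_\kappa$ vanish.

In the first case, (\ref{iso}) shows for every image that the Fourier transform of $g(ix)e^{-x^2/8}$ vanishes. So $g=0$, while at $-\xi$ there are nonzero images with $f'=0$. The second case is symmetric. To define $\tau$ for finite $k$, fix one peak at $(z,\xi)$, and put $\tau=1$ if and only if its mollification has $|\partial w(z)|\ge|\bar\partial w(z)|$.
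\qed

A peak at one point is, after normalization, an image at all points within $O(k^{-1/2})$. So regular points that close have the same type for large $k$. The values of $G$ for overlapping cells differ by $o(t)$, so the type does not depend on the cell.

\section{Proof of Theorem \ref{main}}

\begin{lemma}\label{const}
There is $c>0$ such that $\tau$ takes a single value at most points of $B(\zeta_*,c\ell)$.
\end{lemma}
\pf Take $z_*$ as the origin. Let $\chi\in C_0^\infty(B(0,3))$ equal $1$ on $B(0,2)$. Let $X_1,X_2,X_3$ be the functions $\chi y_1,\chi y_2,\chi$ evaluated at $y/\ell$. Put
\[
\psi=k(\xi_*+\omega)\cdot y+k\alpha'|y|^2+t\sum\varsigma_iX_i,\qquad\alpha'\in\{4\alpha,8\alpha\},\quad|\omega|\le\ell,\quad|\varsigma_i|\le\varsigma_0,
\]
where $\varsigma_0$ is a small constant. Let $\mathcal H$ be the space of $L_1$-solutions in the unit disc, with the weighted $H^1$ norm given by $k\xi_*\cdot y+2k\alpha|y|^2$. The operator
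\[
\mathcal S=e^{-G_*+C_1t}\,T:\ \mathcal H\to L^2(B(-z_*,1/2),e^{-2\psi})
\]
is compact. Let $\Pi$ be the spectral projection of $\mathcal S\mathcal S^*$ for $(1,\infty)$. It has finite rank. We multiply by $e^{-\psi}$ and regard $\Pi$ as a projection in unweighted $L^2$, with kernel $\Pi(x,y)$.

{\it Step 1: the local form of $\Pi$.} Let $(z,\nabla\psi(z)/k)$ be regular, say of type $+1$. Let $Q(Y)$ be the quadratic Taylor part of $\psi$ at $z$ in the variable $Y$. Let $\mathcal F$ be the space of entire functions in $L^2(e^{-2Q})$.

A vector in the range of $\Pi$ has the form $\mathcal Su$ with $\|u\|\le\|\mathcal Su\|$. After normalization it is an image at our point. So its amplitude is $(f,0)$, with $f\in\mathcal F$ of no larger norm. Conversely, if $C_1$ is large, peaks of shape $H_0$ satisfy $\|u\|=o(\|\mathcal Su\|)$. Since $\|(1-\Pi)\mathcal Su\|\le\|u\|$, they lie asymptotically in the range. Their amplitudes $e^{\kappa Y}$ span a dense subspace of $\mathcal F$, and they converge in norm because of their Gaussian bounds. Therefore the reproducing vector $\Pi(\cdot,z)$, rescaled and with its oscillating factor removed, converges in norm to that of $\mathcal F$. With $b=\Delta\psi(z)/(2k)$, this gives
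\begin{equation}\label{ker}
k^{-1}|\Pi(z+Y/\sqrt k,z)|=\frac b\pi e^{-b|Y|^2/2}+o(1).
\end{equation}
For type $-1$ the same holds with the conjugate space. For each $\varsigma$, most pairs $(z,\omega)$ with $|z|\le3\ell$ give regular points.

{\it Step 2: there are no long-range contributions.} For bounded $X$ put
\[
\mathcal E(X)=\|(1-\Pi)X\Pi\|_{HS}^2=\frac12\iint|X(x)-X(y)|^2|\Pi(x,y)|^2dx\,dy .
\]
By (\ref{ker}), pairs at distance $O(k^{-1/2})$ already contribute $\frac1{4\pi}\int|\nabla X_i|^2$ to $\mathcal E(X_i)$ in the limit. We show that this is all of it.

Let $F(\varsigma)$ be the sum of $\log^+$ of the singular values of $\mathcal S$. It is the maximum, over finite orthonormal systems $u_j$ in $\mathcal H$, of $\frac12\log\det\langle\mathcal Su_j,\mathcal Su_l\rangle$. Each of these functions is convex in $\varsigma_i$. For the maximizing system, its first two derivatives are $-t\tr(\Pi X_i)$ and $2t^2\mathcal E(X_i)$. Hence $F$ is convex and
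\[
2t\int_{-\varsigma_0}^{\varsigma_0}\mathcal E(X_i)\,d\varsigma_i\le\tr(\Pi X_i)\big|_{\varsigma_i=-\varsigma_0}-\tr(\Pi X_i)\big|_{\varsigma_i=\varsigma_0}.
\]
By (\ref{ker}) and Lemma \ref{amp}, 1), we have $\tr(\Pi X_i)=\frac1{2\pi}\int X_i\Delta\psi+o(t)$ in the mean over $\omega$. So the right side is $\frac{\varsigma_0t}\pi\int|\nabla X_i|^2+o(t)$. Together with the lower bound, this gives
\begin{equation}\label{tight}
\mathcal E(X_i)=\frac1{4\pi}\int|\nabla X_i|^2+o(1),\qquad i=1,2,3,
\end{equation}
for most $(\varsigma,\omega)$. Fix $\varsigma$ so that this holds for most $\omega$. Fix such an $\omega$ for which also most $z$ give regular points, and write $\tau(z)=\tau(z,\nabla\psi(z)/k)$.

{\it Step 3: $\tau(z)$ is essentially constant.} Let $X$ be complex-valued and supported in $B(0,\ell)$, with $|\nabla X|\le C/\ell$ and $|D^2X|=o(\sqrt k/\ell)$. It may depend on $k$. The kernel $C'\sum|X_i(x)-X_i(y)|^2-|X(x)-X(y)|^2$ is nonnegative for large $C'$. Integrate it against $|\Pi|^2$, keep only the pairs at distance $O(k^{-1/2})$, and use (\ref{tight}). We get
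\begin{equation}\label{up}
\mathcal E(X)\le\frac1{2\pi}\int(|\partial X|^2+|\bar\partial X|^2)+o(1).
\end{equation}

On the other hand, $\mathcal E(X)=\int\|(1-\Pi)(X-X(z))\Pi(\cdot,z)\|^2dz$. At a point of type $+1$, the vector $(X-X(z))\Pi(\cdot,z)$ is locally proportional to $(Y\partial X+\bar Y\bar\partial X)K(Y)$, where $K$ is the reproducing vector of $\mathcal F$ at $0$. The function $\bar YK$ is orthogonal to $\mathcal F$, and hence asymptotically to the range of $\Pi$. Testing against it, and arguing in the same way for type $-1$, we obtain
\[
\mathcal E(X)\ge\frac1\pi\int_{\tau=1}|\bar\partial X|^2+\frac1\pi\int_{\tau=-1}|\partial X|^2-o(1).
\]
Compare this with (\ref{up}) for both $X$ and $\bar X$. It follows that $\int\tau(|\partial X|^2-|\bar\partial X|^2)\to0$. The expression in parentheses is the Jacobian of $X$.

Rescale $\ell$ to $1$. Take $\Re X=f$ supported in $B_{1/2}$, and let $\Im X$ be a coordinate function there. Then $\int\tau\nabla f\to0$. Since nearby regular points have the same type, mollification at a suitable scale much larger than $t^{-1/2}$ changes $\tau$ by $o(1)$ in $L^1$. Hence $\int\tau\nabla f\to0$ for all uniformly Lipschitz $f$ supported in $B_{1/3}$.

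Let $\bar\tau$ be the mean of $\tau$ on $B_{1/3}$. Solve $\dv U=\tau-\bar\tau$ with $U$ bounded in $H_0^1(B_{1/3})$. The Lipschitz truncation $U_A$ of $U$ at level $A$ has $\|\nabla(U-U_A)\|_1\le C/A$. So $\int|\tau-\bar\tau|^2=\int\tau\dv U\le C/A+o(1)$ for every $A$. Thus $\tau(z)$ takes a single value at most points of $B(0,\ell/3)$.

{\it Step 4.} The two values of $\alpha'$ give two families of graphs $\xi=\nabla\psi(z)/k$, with parameters $\omega$ and $\omega'$. For small $\varsigma_0$, the pair $(\omega,\omega')$ is a bi-Lipschitz system of coordinates, and a product neighborhood of $\zeta_*$ of size comparable to $\ell$ lies over $B(0,\ell/3)$. At most points of it, $\tau$ equals a function of $\omega$ and also a function of $\omega'$. So it is constant at most points.
\qed

\medskip
\noindent{\bf Proof of Theorem \ref{main}.} Join $(z_*,\xi_*)$ to $(z_*,-\xi_*)$ along the circle by steps of length at most $c\ell/2$. Consecutive balls from Lemma \ref{const} overlap in a fixed fraction of their volume. So for large $k$ they all have the same prevailing type. This contradicts (\ref{odd}).

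Hence $\mathcal M(z,d)$ is bounded as $d\to0$ for almost every $z\in\mathcal O$. Apply this bound to $u-u(z)$. Since $T1=1$ and $u$ is continuous, $Tu(z)=u(z)$. Thus $T$ is the identity.

Let $z$ be a Lebesgue point of both conductivities. Solve $L_1u'=r^{-2}f((\cdot-z)/r)$ in $H_0^1(B(z,r))$, where $f\in C_0^\infty(B(0,1/4))$ has integral $1$. Then $\|\nabla u'\|_2\le C$. Take a cutoff $\chi$ in $B(z,r)$ equal to $1$ on $B(z,r/2)$, and use (\ref{flux}) with $u=1$:
\[
\int\gamma_2\nabla u'\cdot\nabla\chi=\int\gamma_1\nabla u'\cdot\nabla\chi=-1 .
\]
As $r\to0$, the two integrals equal $\gamma_j(z)\int\nabla u'\cdot\nabla\chi+o(1)$. Therefore $\gamma_1(z)=\gamma_2(z)$.
\qed

\section{Boundary values of $\gamma$ via the D-t-N map}

It remains to justify the extension used in section 2. For real conductivities, boundary determination of this kind is due to Brown \cite{brown}.

\begin{lemma}\label{bd}
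Under the assumptions of Theorem \ref{main}, with $s<1$, the conductivities have bounded extensions to $\mathbb C$ that agree outside $\mathcal O$ and satisfy $\Re\gamma_j\ge c>0$ and $\gamma_j-1\in H^s(\mathbb C)$.
\end{lemma}
\pf Let $\gamma$ be either conductivity. Since $s>1/2$, almost every $x\in\partial\mathcal O$ with respect to length is a Lebesgue point of $\gamma$, with the value $\gamma(x)$ given by the trace. Fix a real bump $f$ with $f(0)=1$, and put $f_r=f((\cdot-x)/r)$. Let $h$ be harmonic in $\mathcal O$ and let $u$ solve (\ref{eq}), both with the trace $f_r$. Then $\|\nabla h\|_2\asymp1$, $\|\nabla u\|_2\le C$, and
\[
\langle\Lambda_\gamma f_r,f_r\rangle=\gamma(x)\|\nabla h\|_2^2+\int_{\mathcal O}(\gamma-\gamma(x))\nabla u\cdot\nabla h .
\]
The $W^{1,3}$ estimate for the Dirichlet problem in a Lipschitz domain \cite{jk} gives $\|\nabla h\|_3\le Cr^{-1/3}$. So the part of the integral over $B(x,Ar)$ tends to zero with $r$. Since $h$ is bounded and vanishes on the boundary away from $x$, Caccioppoli's inequality with a logarithmic cutoff bounds the rest by $C(\log A)^{-1/2}$. Hence $\Lambda_\gamma$ determines $\gamma(x)$.

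Thus $\gamma_1-\gamma_2$ has zero trace, and its extension by zero belongs to $H^s(\mathbb C)$. Extend $\gamma_1-1$ to $H^s(\mathbb C)$, and put $\gamma_2=\gamma_1$ outside $\mathcal O$. Finally, compose both functions with the projection onto a compact convex subset of the open right half-plane that contains $1$ and the ranges of the original conductivities.
\qed

\end{document}
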